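\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\w}{\mathfrak w}
\newcommand{\vv}{\mathbf v}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Radiative drift of a vortex in the lake equation]{Radiative drift of a concentrated vortex\\ in the rotating lake equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

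\begin{document}

\begin{abstract}
We study a vortex of radius $\e$ in the lake equations with Coriolis force, in a channel of variable depth. By Richardson's law the vortex travels along a level line of the depth. We prove that, if it travels at the speed of a Rossby wave, it crosses the level lines over a distance of order one in a time of order $\log\frac1\e$. The drift obeys an explicit irreversible equation, which we derive from the nonlinear inviscid system for all but countably many speeds. On an exponential shelf the result holds for all rescaled times: slow cyclones cross the lake towards its shallow shore, while fast cyclones and anticyclones keep their depth.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Statement of the problem}
Let $\Omega=\R\times(0,\pi)$, with points $z=(x,y)$. The depth $b>0$ and the Coriolis parameter $f$ are smooth functions of $y\in[0,\pi]$. The rotating lake equations are
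\[
\dv(bu)=0,\qquad \partial_tu+(u\cdot\nabla)u+fu^\perp=-\nabla P,\qquad u_2=0\ \text{on }\partial\Omega,
\]
where $u^\perp=(-u_2,u_1)$. They transport the potential vorticity $(\curl u+f)/b$. Its value at rest is $Q=f/b$, and we assume throughout that
\[ Q'>0\quad\text{on }[0,\pi]. \]
This is the case when $f$ is a positive constant and $b'<0$.

Richardson~\cite{R} found formally that a vortex of circulation $\Gamma$ and radius $\e$ follows a level line of $b$ with speed $\frac{\Gamma}{4\pi}\frac{b'}{b}\log\frac1\e$. Dekeyser~\cite{D} constructed steady vortex pairs with $\Gamma\sim1/\log\frac1\e$ by maximizing the energy among rearrangements; there the Coriolis force is represented by a prescribed external flow. For $f=0$, Richardson's law was proved by Dekeyser \& Van Schaftingen~\cite{DVS}, and for several vortices by Hientzsch, Lacave \& Miot~\cite{HLM} (see also~\cite{M} for a mean-field limit). These proofs follow the vortex over a bounded distance, and the vortex keeps its depth.

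In a rotating lake the ambient potential vorticity is itself transported, and it supports Rossby waves. Experiments show that cyclones climb towards shallow water~\cite{CKH}. The effect of wave radiation on a vortex has been computed formally in several models, by Flierl \& Haines~\cite{FH}, McDonald~\cite{McD}, Dunn, McDonald \& Johnson~\cite{DMJ} and Crowe \& Johnson~\cite{CJ}. Rigorous laws of friction by radiation are known for a particle in an ideal Bose gas~\cite{FG} and for a fast charge in a screened plasma~\cite{HW}. We know of no such theorem for a vortex in a lake. The aim of this article is to prove one, in the scaling of~\cite{D}, up to the time at which the change of depth is of order one.

\subsection*{Formal statement and results}
Fix $\gamma\ne0$, $Y_0\in(0,\pi)$, and a probability density $\varpi$ on $\R^2$ which is bounded, radial, non increasing and compactly supported. Set
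\[ L=\log\frac1\e,\qquad\delta=\frac1L,\qquad\Gamma=\gamma\delta,\qquad V(y)=\frac{\gamma\,b'(y)}{4\pi\,b(y)} .\]
Thus Richardson's speed $V$ is of order one, like the speed of the waves. The initial flow is the finite energy flow with
\[ \curl u(0)=\Gamma\nu_0,\qquad \nu_0=\e^{-2}\varpi\Big(\frac{z-(0,Y_0)}{\e}\Big)\dd z .\]
The \emph{vortex} at time $t$ is the image $\nu_t$ of the probability measure $\nu_0$ under the flow of $u$.

For $k\in\R$, let $\lambda_1(k)>\lambda_2(k)>\dots>0$ and $\varphi_n(k,\cdot)$ be the eigenvalues and real eigenfunctions of
\begin{equation}\tag{W}\label{SL}
-\Big(\frac{\varphi'}{b}\Big)'+\frac{k^2}{b}\varphi=\frac{Q'}{\lambda}\varphi,\qquad\varphi(0)=\varphi(\pi)=0 ,
\end{equation}
and let $\omega_n(k)=k\lambda_n(k)$. The Rossby waves have stream functions $\varphi_n(k,y)e^{i(kx+\omega_n(k)t)}$. Given a speed $V$, let $N$ be the number of indices $n$ with $0<-V<\lambda_n(0)$. For each $n\le N$ there is a unique $k_n=k_n(V)>0$ with $\lambda_n(k_n)=-V$. We call $V$ \emph{exceptional} if $-V\in\{0,\lambda_1(0),\lambda_2(0),\dots\}$, or if for some $l,m,n\le N$
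\begin{equation}\tag{E}\label{exc}
\omega_n''(k_n)=0,\quad\text{or}\quad \omega_n'(k_n)\in\{0,\lambda_1(0),\lambda_2(0),\dots\},\quad\text{or}\quad k_l=k_m+k_n .
\end{equation}
No positive speed is exceptional, and there are only countably many exceptional speeds (Lemma~\ref{count}). The drift law is
\begin{equation}\tag{D}\label{drift}
b(\bar Y)\frac{\mathrm d\bar Y}{\mathrm ds}=\gamma\,\PP(\bar Y),\quad \bar Y(0)=Y_0,\qquad
\PP(y)=\frac12\sum_{n=1}^N\frac{\varphi_n(k_n,y)^2}{\int_0^\pi\varphi_n(k_n,\cdot)^2/b},
\end{equation}
where $N$ and $k_n$ are computed at the speed $V(y)$.

\begin{maintheorem}\label{A}
Assume that $V_0=V(Y_0)$ is not exceptional. There is $c_0=c_0(b,f,V_0)>0$ with the following property. Let $\bar Y$ solve \eqref{drift} on $[0,S]$, with
\begin{equation}\tag{S}\label{slow}
S\max_{[0,S]}\Big|\frac{\mathrm d}{\mathrm ds}V(\bar Y)\Big|\le c_0 .
\end{equation}
Then there is $\kappa>0$ such that, for every $\sigma>0$ and all sufficiently small $\e$, there is a curve $X=(X_1,Y)$ which satisfies for all $t=sL$, $0\le s\le S$:
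\begin{gather*}
\nu_t\big(\Omega\setminus B(X(t),\e^\kappa)\big)\le\e^\kappa,\\
|Y(t)-\bar Y(s)|+\Big|\frac{X_1(t)}{L}-\int_0^sV(\bar Y)\Big|\le L^{\sigma-1}.
\end{gather*}
Moreover, between times $0$ and $t$ the kinetic energy of the flow induced by the vortex is multiplied by $b(\bar Y(s))/b(Y_0)+o(1)$.
\end{maintheorem}

Condition \eqref{slow} always holds for some $S>0$ independent of $\e$. Since $\varphi_1$ has no interior zero, $\PP>0$ as soon as $N\ge1$, and the vortex then crosses the level lines over a distance of order one. If $N=0$, every $S$ is allowed and the vortex keeps its depth. Every $S$ is also allowed on the classical shelf of Buchwald \& Adams~\cite{BA}, where the law takes a simple form.

\begin{maintheorem}\label{B}
Let $b=e^{-2\alpha y}$, where $\alpha$ and $f$ are positive constants, and let $N$ be the number of integers $n\ge1$ with $n^2+\alpha^2<4\pi f/\gamma$. For every $\gamma\neq0$ outside a countable subset of $(0,4\pi f/(1+\alpha^2)]$, the conclusions of Theorem~\ref{A} hold for every $S>0$, with
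\[ \frac{\mathrm d\bar Y}{\mathrm ds}=\frac\gamma\pi\sum_{n=1}^N\sin^2(n\bar Y). \]
In particular
\[ \lim_{s\to\infty}\lim_{\e\to0}Y(sL)=\begin{cases}\pi&\text{if }0<\gamma<4\pi f/(1+\alpha^2),\\ Y_0&\text{otherwise.}\end{cases} \]
\end{maintheorem}

The rotation rate enters this law only through the integer $N$. We do not treat non radial cores, exceptional speeds, or times beyond \eqref{slow}, where the wake may form caustics.

\subsection*{Method and insights of the proof}
The waves have amplitude $\delta$ and must be followed for a time $1/\delta$, so the nonlinear terms cannot be discarded. Near the vortex they are not even small, since fluid is carried across the level lines.

After the preliminaries of \emph{section 1}, we prove in \emph{section 2} that the core survives. As in~\cite{BCM,D,DVS}, concentration is deduced from the energy. Here the vortex gives a fixed fraction of its energy to the waves, so we compare its energy with that of the best rearrangement at the current depth. A virial identity leads to an estimate of Osgood type for the difference.

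In \emph{section 3} we build an approximate wave field along the true trajectory. Its singular part is a multiple of the stream function of the vortex, so that the most singular nonlinear term vanishes. The quadratic terms in the wake are removed by a normal form~\cite{Sh}.

In \emph{section 4} we prove that this field is stable, using a relative version of the pseudomomentum of~\cite{KM} and a ghost weight in the manner of Alinhac~\cite{Al}. The drift is obtained by testing the equation against the \emph{advanced} linear wave (for a formal use of an adjoint problem, see~\cite{FH}). This wave lies ahead of the vortex and does not meet the wake. Theorem~\ref{B} is proved in \emph{section 5}.

\section{The stream function}

Constants never depend on $\e$ or on time, and $\e$ is always small enough.

\subsection{Basic framework}
Write $\mathrm d\mu=b\dd z$ and $\vv[\psi]=b^{-1}(\partial_y\psi,-\partial_x\psi)$, so that
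\begin{equation}\label{anti}
\vv[\psi]\cdot\nabla g=-\vv[g]\cdot\nabla\psi .
\end{equation}
Let $K(z,z')$ be the Dirichlet Green's function of $-\dv(b^{-1}\nabla\,\cdot\,)$. We set $K\xi=\int K(\cdot,z')\xi(z')\dd\mu(z')$ for a function, $K\nu=\int K(\cdot,z')\dd\nu(z')$ for a measure, and $u_\xi=\vv[K\xi]$, $u_\nu=\vv[K\nu]$. The kernel is symmetric and invariant under translations and reflections in $x$. Hence $\partial_xK$ is antisymmetric.

Let $Q+\eta$ be the function obtained by transporting $Q$ with the flow. With $D_t=\partial_t+u\cdot\nabla$ and $p=Q'/b$, the lake equations say that $\nu$ is transported and that
\begin{equation}\label{system}
u=\vv[\psi],\qquad\psi=\Gamma K\nu+K\eta,\qquad D_t\eta=p\,\partial_x\psi,\qquad\eta(0)=0 .
\end{equation}
Yudovich's construction gives a global solution with a log-Lipschitz velocity, a flow preserving $\mu$, and $\eta\in C([0,\infty);L^2)$; see~\cite{LOT} for bounded lakes. It applies in the channel because $K$ decays exponentially. Our results hold for any such solution.

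We have $|\eta|\lesssim1$, and the density of $\nu$ is at most $C\e^{-2}$. With $d=|z-z'|$, it follows that for every Borel set $F$
\begin{equation}\label{logint}
\int_F\log_+\frac1d\dd\nu(z')\le L\nu(F)+C .
\end{equation}

Let $\Xi=-\frac1{2\pi}\log|\cdot|$, and let $j_\rho$ be a radial mollifier supported in $B(0,\rho)$. The function $g_\rho=\Xi-\Xi*j_\rho$ is radial and supported in the same ball. If $z'_0,z'_\pi$ are the mirror images of $z'$ in the two shores, we set
\[ K^\flat=\sqrt{b(y)b(y')}\,\big(g_\rho(z-z')-g_\rho(z-z'_0)-g_\rho(z-z'_\pi)\big),\qquad K^\sharp=K-K^\flat .\]
Then $\int|K^\flat|\dd z\lesssim\rho^2$ and $\int|\nabla K^\flat|\dd z\lesssim\rho$. The following facts are proved in the appendix.

\begin{proposition}\label{green}
\begin{enumerate}
\item[(a)] $|K|\lesssim(1+\log_+\frac1d)e^{-cd}$, $|\nabla K|\lesssim e^{-cd}/d$ and $K\le\frac{b(y)}{2\pi}\log_+\frac1d+C$. The kernel $\nabla K$ is $\frac12$-H\"older in each variable, with values in $L^1$ of the other.
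\item[(b)] $K=\sqrt{b(y)b(y')}\,(\Xi(z-z')+h(z,z'))$, where $h$ is of class $C^{1,1/2}$ in $\Omega\times\Omega$.
\item[(c)] If $v$ is Lipschitz and $v_2=0$ on $\partial\Omega$, then $K_v=v(z)\cdot\nabla_zK+v(z')\cdot\nabla_{z'}K$ satisfies
$|K_v|\lesssim\|\nabla v\|_\infty+\|v_2\|_\infty(1+\log_+\frac1d)$.
\item[(d)] $|\nabla K^\sharp|\lesssim e^{-cd}/(\rho+d)$. If $|\xi|\le1$, then $|\nabla^2K^\sharp\xi|\lesssim\log\frac1\rho$ and $|\nabla^3K^\sharp\xi|\lesssim\frac1\rho$.
\end{enumerate}
\end{proposition}

\subsection{Pseudomomentum}
Let $\beta(y)=\int_0^yb$. We define the ordinate $Y(t)$ of the vortex by $\beta(Y)=\int\beta\dd\nu$. Since $u\cdot\nabla\beta=-\partial_x\psi$ and $\partial_xK$ is antisymmetric,
\begin{equation}\label{Ydot}
\frac{\mathrm d}{\mathrm dt}\beta(Y)=-\int\partial_xK\eta\dd\nu=\int\eta\,\partial_xK\nu\dd\mu .
\end{equation}
Choose a smooth function $\Phi$ on $\R$, with $c\le\Phi''\le C$, such that $\Phi'(Q)=\beta$. Given a Lipschitz function $\theta(t,z)$, define $q_\theta$ by $\Phi'(q_\theta)=\beta+\theta$ and, with $q=Q+\eta$,
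\[ \mathfrak h_\theta=\Phi(q)-\Phi(q_\theta)-\Phi'(q_\theta)(q-q_\theta)\simeq(q-q_\theta)^2 .\]
As $D_tq=0$, we have
\begin{equation}\label{entropy}
D_t\mathfrak h_\theta=-(q-q_\theta)\,D_t(\beta+\theta).
\end{equation}
For $\theta=0$, this and \eqref{Ydot} give $\int\mathfrak h_0\dd\mu=\Gamma\big(\beta(Y)-\beta(Y(0))\big)$. Hence, for all times,
\begin{equation}\label{apriori}
\|\eta\|_2^2\lesssim\delta,\qquad\|u_\eta\|_\infty\lesssim\|\eta\|_3\lesssim\delta^{1/3}.
\end{equation}

\subsection{Rossby waves}
Let $\LL\theta=K(p\theta)$. After a Fourier transform in $x$, it acts through compact self-adjoint operators $\LL_k$ on $L^2((0,\pi),Q'\dd y)$, with eigenpairs $(\lambda_n(k),\varphi_n(k,\cdot))$. We normalize $\int\varphi_n^2Q'=1$. The eigenvalues are simple, so the eigenpairs may be taken analytic and even in $k$. From \eqref{SL} we get $\lambda_n(k)\lesssim k^{-2}$ and
\begin{equation}\label{FHell}
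\lambda_n'(k)=-2k\lambda_n(k)^2\int_0^\pi\varphi_n^2/b .
\end{equation}
The Fourier transform of $K(\cdot,X)$ is $e^{-ikX_1}\sum_n\lambda_n(k)\varphi_n(k,y)\varphi_n(k,Y)$.

\begin{lemma}\label{count}
The set of exceptional speeds is countable.
\end{lemma}
\begin{proof}
The function $\omega_n$ is analytic and not affine, so the first two conditions in \eqref{exc} hold for countably many $k_n$. If $k_l=k_m+k_n$ with $m\le n$, then $l<m$. The function $k_m+k_n-k_l$ of $V$ is analytic on $(-\lambda_n(0),0)$. Since $k_j'(V)=1/|\lambda_j'(k_j)|$, its derivative tends to $+\infty$ at the left endpoint. Its zeros are therefore isolated.
\end{proof}

\section{Persistence of the vortex core}

In this section $J\subset(0,\pi)$ is a compact interval, and we work on a time interval $[0,t_*]\subset[0,SL]$ on which $Y\in J$.

\subsection{The energy deficit}
Let $E=\frac12\iint K\dd\nu\dd\nu$, so that $\Gamma^2E$ is the kinetic energy of $\Gamma u_\nu$. Fix $\chi_0\in C_c^\infty(0,\pi)$ equal to $1$ near $J$. With $h_0(y)=h(z,z)$ and $c_\varpi=-\iint\log d\;\varpi(z)\varpi(z')\dd z\dd z'$, define
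\[ E_*(y)=\frac{bL}{4\pi}+\chi_0\,b\Big(\frac1{8\pi}\log\frac{b}{b(Y_0)}+\frac{c_\varpi}{4\pi}+\frac{h_0}2\Big),\qquad D=\int E_*\dd\nu-E .\]
By Proposition~\ref{green}(b), $|D(0)|\lesssim L\e$.

\begin{lemma}\label{coercive}
If $D\le1$, there is $Z\in\Omega$ such that $m(r)=1-\nu(B(Z,r))$ satisfies
\[ m(r)\lesssim\min\{\delta,\ \delta|D|+r\}\qquad\text{for }\e^{1/4}\le r\le\delta .\]
\end{lemma}
\begin{proof}
By Proposition~\ref{green}(a) and \eqref{logint},
\[ K\nu(z)\le\frac{b(y)L}{2\pi}\Big(1-\tfrac12\nu\big(\Omega\setminus B(z,\sqrt\e)\big)\Big)+C .\]
Thus $D\ge cL\,(\nu\otimes\nu)\{d\ge\sqrt\e\}-C$, and there is $Z$ with $m(\sqrt\e)\lesssim\delta$. In particular $|Z_2-Y|\lesssim\delta$, so that $\chi_0=1$ near $Z_2$.

Write $m=m(r)$, $b_Z=b(Z_2)$ and $\nu=\nu'+\nu''$, where $\nu'$ is the restriction to $B(Z,r)$. By \eqref{logint}, $\iint K\dd\nu''\dd\nu''\le Cm$. Points outside $B(Z,r)$ are at distance at least $\frac12\e^{1/4}$ from $B(Z,\sqrt\e)$, so \eqref{logint} also gives
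\[ \iint K\dd\nu'\dd\nu''\le m\Big(\frac{b_ZL}{8\pi}+C\Big).\]

The densities of $\nu$ and $\nu_0$ with respect to $\mu$ are $\mu$-rearrangements of each other. Hence the symmetric decreasing rearrangement of the Lebesgue density of $\nu'$ is at most
\[ (1+Cr)\,\tilde\e^{-2}\varpi\Big(\frac{z}{(1+Cr)\tilde\e}\Big),\qquad\tilde\e=\e\sqrt{b(Y_0)/b_Z}.\]
These two functions are bounded by $C\e^{-2}$, are supported in $B(0,C\e)$, and differ by $O(m+r)$ in $L^1$. Riesz's rearrangement inequality \cite[Theorem 3.7]{LL} therefore gives
\[ \iint\log\frac\e d\dd\nu'\dd\nu'\le\frac12\log\frac{b_Z}{b(Y_0)}+c_\varpi+C(m+r).\]
By Proposition~\ref{green}(b), and since $m^2L\lesssim m$,
\[ \frac12\iint K\dd\nu'\dd\nu'\le E_*(Z_2)-m\frac{b_ZL}{2\pi}+C(m+Lr).\]
Finally $E_*\ge0$, so $\int E_*\dd\nu\ge E_*(Z_2)-m\frac{b_ZL}{4\pi}-C(m+Lr)$. Altogether, $D\ge m\frac{b_ZL}{8\pi}-C(m+Lr)$.
\end{proof}

\subsection{Work of a vector field}
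Let
\[ W(v)=\int v\cdot\nabla K\nu\dd\nu=\frac12\iint K_v\dd\nu\dd\nu,\qquad
\TT=\iint\Big(\frac{(z-z')\otimes(z-z')}{d^2}-\frac{\mathrm{Id}}2\Big)\dd\nu\dd\nu .\]
By \eqref{anti}, every smooth function $g(z)$ satisfies
\begin{equation}\label{moment}
\frac{\mathrm d}{\mathrm dt}\int g\dd\nu=\int u\cdot\nabla g\dd\nu=\int u_\eta\cdot\nabla g\dd\nu-\Gamma W(\vv[g]).
\end{equation}

\begin{lemma}\label{work}
Let $Z$, $r$ and $m=m(r)$ be as in Lemma~\ref{coercive}. Let $v$ be a $C^2$ field with $\dv(bv)=0$ and $v_2=0$ on $\partial\Omega$, and put $[v]=\|\nabla v\|_\infty+L\|v_2\|_\infty$. Then $|W(v)|\lesssim[v]$ and, with all functions evaluated at $Z$,
\[ W(v)=v_2\Big(E_*'-\frac{b'}b(E_*-E)\Big)-\frac b{4\pi}\nabla v:\TT+O\big((m+\sqrt r)[v]+r\|\nabla^2v\|_\infty\big).\]
\end{lemma}
\begin{proof}
Proposition~\ref{green}(c) and \eqref{logint} give the first bound. They also show that pairs outside $B(Z,r)^2$ contribute $O(m[v])$. On $B(Z,r)^2$ we differentiate the formula of Proposition~\ref{green}(b) and freeze the coefficients at $Z$. Since $\partial_xh=-\partial_{x'}h$, we obtain, up to the stated error,
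\[ W(v)=v_2\frac{b'}bE-\frac b{4\pi}\Big(\nabla v:\TT+\frac12\dv v\Big)+\frac12v_2bh_0' .\]
It remains to use $b\dv v=-v_2b'$ and $E_*'=\frac{b'}bE_*+\frac{b'}{8\pi}+\frac12bh_0'$.
\end{proof}

\subsection{Concentration for long times}

\begin{proposition}\label{core}
There are $\kappa>0$ and a $C^1$ curve $X=(X_1,Y)$, with $X_1(0)=0$, such that on $[0,t_*]$
\[ \nu\big(\Omega\setminus B(X,\e^\kappa)\big)\le\e^\kappa,\qquad E=\frac{b(Y)L}{4\pi}+O(1),\qquad|\dot X-(V(Y),0)|\lesssim\delta+\|u_\eta\|_\infty .\]
\end{proposition}
\begin{proof}
Let $\rho=\e^{a}$ with $0<a\le\frac1{16}$, and take $r=\rho^4$ and $m=m(r)$. We argue as long as $|D|\le1$. The constants in Steps 1 to 3 do not depend on $a$.

\emph{Step 1: derivative of the deficit.} Since $u_\nu\cdot\nabla K\nu=0$, we have $\dot E=W(u_\eta)$. Put $v=\vv[K^\sharp\eta+\Gamma E_*]$. By \eqref{anti} and \eqref{moment},
\[ \dot D=\int v\cdot\nabla E_*\dd\nu-W(v)+\int u_\nu\cdot\nabla K^\flat\eta\dd\nu+O(L\rho).\]
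By \eqref{apriori} and Proposition~\ref{green}(d), $|v_2|\lesssim\delta^{1/3}$, $|\nabla v|\lesssim\log\frac1\rho$ and $|\nabla^2v|\lesssim\frac1\rho$. The matrix
\[ \Sigma=\int\chi_0\,\big((b\nabla v)*j_{\rho^2}\big)\dd\nu \]
thus equals $b\nabla v(Z)+O(m\log\frac1\rho+\rho)$. Moreover $E_*(Z_2)-E=D+O(Lm+Lr)$. Lemma~\ref{work} gives
\begin{equation}\label{Ddot}
\dot D=\frac{\Sigma:\TT}{4\pi}+\int u_\nu\cdot\nabla K^\flat\eta\dd\nu+O(\mathfrak e),\qquad
\mathfrak e=m\log\frac1\rho+\delta^{1/3}(|D|+Lm)+L\rho .
\end{equation}
We show that the first two terms are, up to $O(\mathfrak e)$, derivatives of small quantities.

\emph{Step 2: the strain.} For a symmetric matrix $A$ of norm one, let $g(z)=\frac12(z\cdot Az)\chi(|z|/\rho^3)$, where $\chi$ is a cut-off function equal to $1$ near $0$. Set
\[ \tilde g(z)=\chi_0(y)\int\chi_0(y')g(z-z')\dd\nu(z'),\qquad M_A=\int\tilde g\dd\nu .\]
Then $|\nabla^j\tilde g|\lesssim\rho^{6-3j}$ and $\nabla^2\tilde g(Z)=A+O(m)$. Let $\mathsf J(a_1,a_2)=(a_2,-a_1)$. By symmetry, \eqref{moment} and Lemma~\ref{work},
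\[ \dot M_A=2\int u\cdot\nabla\tilde g\dd\nu=\Gamma\Big(\frac1{2\pi}\mathsf JA:\TT+O(m+\rho)\Big).\]
The matrices $\mathsf JA$ span the traceless matrices, and $\TT$ is traceless. Hence there is a matrix $M(t)$ with $|M|\lesssim\rho^6$ and $\TT=\dot M/\Gamma+O(m+\rho)$.

By \eqref{system}, $\partial_tK^\sharp\eta=\int(\eta\,u\cdot\nabla_{z'}K^\sharp-Q'u_2K^\sharp)\dd\mu$. This is $O(1/\rho)$, because $u$ is bounded in $L^1+L^\infty$. We put the two space derivatives in $\Sigma$ on the mollifier and use \eqref{moment}, which gives $|\dot\Sigma|\lesssim\rho^{-5}$. Therefore
\[ \Sigma:\TT=\frac{\mathrm d}{\mathrm dt}\frac{\Sigma:M}\Gamma+O(\mathfrak e).\]

\emph{Step 3: the small scales.} Let $I=\int K^\flat\eta\dd\nu=O(\rho^2)$. By \eqref{system},
\[ \dot I=\int u\cdot\nabla K^\flat\eta\dd\nu+\int\big(\eta\,u\cdot\nabla K^\flat\nu-Q'u_2K^\flat\nu\big)\dd\mu .\]
The terms containing $u_\eta$ or $Q'$ are $O(\rho)$, and $\vv[K^\flat\nu]\cdot\nabla K^\flat\nu=0$. Thus
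\[ \frac{\dot I}\Gamma=\int u_\nu\cdot\nabla K^\flat\eta\dd\nu+\int\eta\,\vv[K^\sharp\nu]\cdot\nabla K^\flat\nu\dd\mu+O(L\rho).\]
For all $z',z''$, the integral $\int|\vv[K^\sharp(\cdot,z')]\cdot\nabla K^\flat(\cdot,z'')|\dd z$ is $O(1)$. Suppose that $z',z''\in B(Z,r)$. On $B(z'',\rho)$ the gradients of both kernels are then parallel to $z-z''$, up to $O(r\rho^{-2}+\log\frac1\rho)$ for $K^\sharp$ and up to $O(|g_\rho(z-z'')|)$ for $K^\flat$. In that case the integral is $O(L\rho)$. We conclude that
\[ \int u_\nu\cdot\nabla K^\flat\eta\dd\nu=\frac{\dot I}\Gamma+O(m+L\rho).\]

\emph{Step 4: iteration.} We integrate \eqref{Ddot} and use $m\lesssim\delta|D|+\rho^4$. For $t_0\le t\le t_*$,
\[ |D(t)|\le|D(t_0)|+\rho^{1/2}+C_1(a+\delta^{1/3})\int_{t_0}^t|D| ,\]
with $C_1$ independent of $a$. If $t-t_0\le L/(8C_1)$, the factor in Gronwall's lemma is at most $\rho^{-1/5}$. So $|D(t_0)|\le\rho^{1/2}$ implies $|D(t)|\le\rho^{1/4}$. We start with $a=\frac1{16}$ and halve $a$ on each new interval. After at most $8C_1S+1$ steps we obtain $|D|\le\e^{2\kappa}$ on $[0,t_*]$, for some $\kappa\in(0,\frac18)$. Lemma~\ref{coercive} then gives $m(\e^{2\kappa})\lesssim\e^{2\kappa}$. The formula for $E$ follows, and so does $|Y-Z_2|\lesssim\e^{2\kappa}$.

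\emph{Step 5: the abscissa.} Let $g=\chi_0(y)e^{ix}$, so that $\int g\dd\nu=e^{iZ_1}+O(\e^{2\kappa})$. Let $X_1$ be the continuous argument of this number with $X_1(0)=0$. The continuous function $\nu(B(X,1))$ takes only values close to $0$ or $1$, so it stays close to $1$. Hence $|X-Z|\lesssim\e^{2\kappa}$. Lemma~\ref{work} gives $-\Gamma W(\vv[g])=iV(Y)e^{iZ_1}+O(\delta)$. The bound on $\dot X$ now follows from \eqref{moment} and \eqref{Ydot}.
\end{proof}

\section{Construction of the wave field}

Let $J$ contain $\bar Y([0,S])$ in its interior. Let $[0,t_*]\subset[0,SL]$ be the largest interval on which
\begin{equation}\label{boot}
|Y(t)-\bar Y(\delta t)|\le\delta^{3/4},\qquad U(t):=\delta+\|u_\eta(t)\|_\infty\le\delta^{3/4}.
\end{equation}
From now on $t\le t_*$ and $r=|z-X(t)|$. We use the weights
\[ \w_j=\frac{1+r^{-j}}{(1+r)^4}\quad(j=0,\tfrac12,1),\qquad
\w_\pm=\big(1+\dist(\pm(x-X_1),[0,C_2L])\big)^{-4},\]
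where $C_2$ is a large constant. Note that $\w_+\w_-\lesssim\w_0\lesssim\w_\pm$. By Proposition~\ref{green}(a), $\nabla K$ maps $O(\w_{1/2})$ to $O(\w_0)$, and $O(\w_+)$ to $O(\w_+)$.

For $n\le N$, let $I_n$ be a small interval around $k_n(V_0)$. Let $\chi_n$ be smooth and even, supported in the interior of $\pm I_n$, and equal to $1$ near $\pm k_n(V_0)$. Let $\Pi$ be the multiplier $\sum_{n\le N}\chi_n(k)P_n(k)$, where $P_n(k)$ is the orthogonal projection on $\varphi_n(k,\cdot)$. If $N=0$, then $\Pi=0$.

At $V_0$ we have $-\omega_n'(k_n)-V_0=k_n|\lambda_n'(k_n)|=:G_n>0$. We take the $I_n$, and then $c_0\le|V_0|/8$, so small that the following holds for $|V-V_0|\le2c_0$. The number $-V$ is none of the $\lambda_n(0)$, we have $\chi_n=1$ near $k_n(V)$, and
\begin{equation}\label{gap}
\omega_n''\ne0,\qquad\tfrac12G_n\le-\omega_n'-V\le2G_n\qquad\text{on }\bar I_n .
\end{equation}
Two more smallness conditions, which involve only $b$, $f$ and $V_0$, appear in the proofs of Lemmas~\ref{wake} and~\ref{normal}. By \eqref{slow}, \eqref{boot} and Proposition~\ref{core}, both $V(Y)$ and $\dot X_1$ are within $2c_0$ of $V_0$.

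\subsection{The near field}
Write $V=V(Y(t))$. The stream function of the point vortex and its truncation are
\[ \psi_X=\Gamma K(\cdot,X),\qquad\psi_0=\psi_X+\frac\Gamma{2\pi}\sqrt{b(y)b(Y)}\,\log\min\{1,r/\delta^3\}.\]
We have $|\nabla\psi_0|\lesssim\min\{\delta\w_1,\delta^{-2}\}$, and $|\nabla\psi_0|\lesssim1$ for $r<\delta^3$. Propositions~\ref{green}(a) and~\ref{core} give $\|\Gamma u_\nu-\vv[\psi_X]\|_1\lesssim\e^{\kappa/2}$. Treating the regions $r<\delta^3$ and $r>\delta^3$ separately, we get
\begin{equation}\label{point}
u=\vv[\psi_0]+u_\eta+\tilde u,\qquad\int|\tilde u|\,(1+|\nabla\psi_0|)\dd z\lesssim\delta^3 .
\end{equation}
By the choice of $\chi_n$, the multiplier $\RR=(V+\LL)^{-1}(1-\Pi)$ is well defined. Set
\[ \theta_0=-\frac{\psi_0}V+\tilde\theta_0,\qquad\tilde\theta_0=\frac1V(\Pi+\LL\RR)\psi_X .\]

\begin{lemma}\label{near}
The function $\theta_0$ is even in $x-X_1$. We have $|\tilde\theta_0|+|\nabla\tilde\theta_0|\lesssim\delta\w_0$ and
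\[ \partial_t\theta_0-\partial_x(\LL\theta_0+\psi_0)=-\partial_x\Pi\psi_X+O(\delta U\w_1).\]
\end{lemma}
\begin{proof}
All the multipliers are even in $k$, which gives the parity. Let $L^q_*$ be the space of functions $g$ with $(1+r)^4g\in L^q$. The symbols of $\RR$ and $\partial_V\RR$ have bounded derivatives in $k$ of all orders, so these operators are bounded on $L^2_*$. The operators $\Pi$ and $\LL$ map $L^{3/2}_*$ and $L^2_*$ to $L^2_*\cap L^\infty_*$, and their gradients map $L^3_*$ to $L^\infty_*$. The identity
\[ V\RR=1-\Pi-\LL\RR \]
shows that $\RR$ is bounded on $L^2_*\cap L^q_*$ for $2\le q\le\infty$.

We regard our functions as functions of $(x-X_1,y,Y)$. Then $\psi_X$ is $O(\delta)$ in $L^2_*\cap L^3_*$, and $\partial_Y\psi_X$ is $O(\delta)$ in $L^{3/2}_*$. Since $\LL$ and $\RR$ commute, $\tilde\theta_0$, $\nabla\tilde\theta_0$ and $\partial_Y\tilde\theta_0$ are $O(\delta\w_0)$. Also $|\partial_Y\psi_0|\lesssim\delta\w_1$. By Proposition~\ref{core}, $\partial_t\theta_0=-V\partial_x\theta_0+O(\delta U\w_1)$.

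Finally $\theta_0=-\RR\psi_X+(\psi_X-\psi_0)/V$, so that
\[ (V+\LL)\theta_0+\psi_0=\Pi\psi_X+\LL(\psi_X-\psi_0)/V .\]
The gradient of the last term is $O(\delta^4\w_0)$.
\end{proof}

\subsection{The wake}
Fix $t_1\le t_*$. The \emph{retarded} wave $\theta_+$ and the \emph{advanced} wave $\theta_-$ are defined, on $[0,t_*]$ and $[0,t_1]$ respectively, by
\[ \partial_t\theta_\pm-\partial_x\LL\theta_\pm=\partial_x\Pi\psi_X,\qquad\theta_+(0)=0,\qquad\theta_-(t_1)=0 .\]
By Lemma~\ref{near},
\begin{equation}\label{linear}
(\partial_t-\partial_x\LL)(\theta_0+\theta_\pm)=\partial_x\psi_0+O(\delta U\w_1).
\end{equation}
In Fourier variables, $\hat\theta_+=\sum_{n\le N}\varphi_n(k,y)\hat a_n(t,k)$, where
\begin{equation}\label{amplitude}
\partial_t\hat a_n=i\omega_n\hat a_n+i\Gamma\omega_n\chi_n\varphi_n(k,Y)e^{-ikX_1},\qquad \hat a_n(0)=0 .
\end{equation}

\begin{lemma}\label{wake}
We have $|a_n|\lesssim\delta\w_+$ and $|\theta_\pm|+|\nabla\theta_\pm|\lesssim\delta\w_\pm$, uniformly in $t_1$.
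\end{lemma}
\begin{proof}
The change of variables $(x,t)\mapsto(-x,t_1-t)$ reduces the advanced case to the retarded one. Drop the index $n$. By Duhamel's formula and complex conjugation, it suffices to prove that
\[ \Big|\int_0^tF\dd\tau\Big|\lesssim\w_+,\qquad F=\int c(k,Y(\tau))\,e^{i(k(x-X_1(\tau))+\omega(k)T)}\dd k,\qquad T=t-\tau,\]
for a smooth amplitude $c$ supported in $I\cap\operatorname{supp}\chi$. Put $\ell=x-X_1(t)$. By \eqref{gap}, the $k$-derivative of the phase lies between $\ell-2GT$ and $\ell-\frac12GT$. Integration by parts gives $|F|\lesssim(1+|\ell|+T)^{-5}$, unless
\[ \ell\ge1\qquad\text{and}\qquad\ell/(4G)\le T\le4\ell/G .\]
This forces $\ell\le4GSL\le C_2L$. It remains to show that these values of $\tau$ contribute $O(1)$.

The stationary phase formula \cite[Section 7.7]{H} gives
\[ F=T^{-1/2}\tilde c(k,Y(\tau))e^{i\phi(\tau)}+O(T^{-3/2}),\qquad\phi=k(x-X_1(\tau))+\omega(k)T .\]
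Here $\tilde c$ is smooth, and $k=k(\tau)\in I$ solves $-\omega'(k)=(x-X_1(\tau))/T$. The main term is absent if there is no solution. Differentiating this relation, we find
\[ -\omega''(k)\dot k=\frac{-\omega'(k)-\dot X_1}T\simeq\frac1T .\]
So $k(\tau)$ is defined on an interval, and is monotone there. Moreover $\dot\phi=-k\dot X_1-\omega(k)$.

Let $\bar V(\tau)=V(\bar Y(\delta\tau))$, and write $\phi=\phi_0+\phi_1$ with $\dot\phi_0=-k\bar V-\omega(k)$. By \eqref{boot}, $|\dot\phi_1|\lesssim\delta^{3/4}$. In
\[ \ddot\phi_0=-\dot k\,(\bar V+\omega'(k))-k\dot{\bar V},\]
the first term has constant sign and is comparable to $1/T$. By \eqref{slow}, $|\dot{\bar V}|\le c_0/T$. If $c_0$ is small, $\ddot\phi_0$ therefore has constant sign and $|\ddot\phi_0|\gtrsim1/\ell$.

The function $A=T^{-1/2}\tilde c\,e^{i\phi_1}$ satisfies $|A|\lesssim\ell^{-1/2}$ and $|\dot A|\lesssim\ell^{-1/2}(\ell^{-1}+\delta^{3/4})$. If $\tau_0$ minimizes $|\dot\phi_0|$, then $|\dot\phi_0|\gtrsim|\tau-\tau_0|/\ell$. We integrate by parts where $|\tau-\tau_0|\ge\sqrt\ell$, using that $1/\dot\phi_0$ is monotone on each side of $\tau_0$. Since $\ell\lesssim1/\delta$, this gives
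\[ \Big|\int Ae^{i\phi_0}\dd\tau\Big|\lesssim\sqrt\ell\,\|A\|_\infty+\ell\log(2+\ell)\|\dot A\|_\infty\lesssim1 .\qedhere\]
\end{proof}

\subsection{The quadratic correction}
For $|\theta|\le1$, Taylor's formula reads $q_\theta=Q+p\theta+p_2\theta^2+O(|\theta|^3)$, with $p_2$ a smooth function of $y$. The self-interaction of the wake is
\[ \mathcal N=\vv[\LL\theta_+]\cdot\nabla\theta_+-\partial_xK(p_2\theta_+^2).\]

\begin{lemma}\label{normal}
There is a real function $\theta_2$ with $\theta_2(0)=0$, $|\theta_2|+|\nabla\theta_2|\lesssim\delta^2\w_+$ and
\[ (\partial_t-\partial_x\LL)\theta_2=-\mathcal N+O(\delta^2\w_0).\]
\end{lemma}
\begin{proof}
The function $\mathcal N$ is a sum of bilinear Fourier multipliers applied to the pairs $(a_n,a_m)$. With $\varphi=\varphi_n(k,y)$ and $\tilde\varphi=\varphi_m(k',y)$, the symmetrized symbols are
\[ \mathfrak n=\frac{i(\lambda_n(k)-\lambda_m(k'))}{2b}\big(k'\tilde\varphi\,\partial_y\varphi-k\varphi\,\partial_y\tilde\varphi\big)-i(k+k')\LL_{k+k'}\Big(\frac{p_2}p\varphi\tilde\varphi\Big).\]
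For $|k|\in I_n$ and $|k'|\in I_m$ we solve
\[ i\big(\omega_n(k)+\omega_m(k')-(k+k')\LL_{k+k'}\big)\mathfrak m=-\mathfrak n .\]
At $(k,k')=(\pm k_n(V_0),\pm k_m(V_0))$, the operator in brackets is $-(k+k')(V_0+\LL_{k+k'})$. If $k+k'\ne0$ there, it is invertible because the third condition in \eqref{exc} fails.

Otherwise $n=m$ and the signs are opposite. Since $\lambda_n$ is even, both $\mathfrak n$ and the operator vanish on the line $k+k'=0$, and we divide them by $k+k'$. At the central point the operator becomes $\omega_n'(k_n)-\LL_0$. It is invertible because the second condition in \eqref{exc} fails.

If the $I_n$ are small enough, we obtain in both cases a solution $\mathfrak m$ which is smooth in $(k,k')$, and also in $y$ by elliptic regularity. We extend it with compact support in $(k,k')$. Let $\theta_2$ be the real part of the sum of the multipliers $\mathfrak m$ applied to $(a_n,a_m)$. Their kernels are rapidly decreasing, so Lemma~\ref{wake} gives the bounds on $\theta_2$. By construction, $(\partial_t-\partial_x\LL)\theta_2+\mathcal N$ consists of the terms in which one amplitude is replaced by the source term of \eqref{amplitude}. That source is $O(\delta\w_0)$.
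\end{proof}

The approximate wave field is
\[ \theta=\theta_0+\theta_++\theta_2,\qquad\eta_a=q_\theta-Q,\qquad\psi_a=\psi_0+K\eta_a .\]
Since $|\theta|\lesssim\delta\log L$, the previous lemmas give
\begin{equation}\label{size}
|\eta_a|\lesssim\delta(\w_{1/2}+\w_+),\qquad|u_{\eta_a}|\lesssim\delta\w_+,\qquad|\nabla\theta|\lesssim\delta(\w_1+\w_+).
\end{equation}

\begin{proposition}\label{residual}
We have $\partial_t\theta+\vv[\psi_a]\cdot\nabla(\beta+\theta)=O(\delta U\w_1+\delta^3\w_+)$.
\end{proposition}
\begin{proof}
The left side equals $\partial_t\theta-\partial_x\psi_a+\vv[\psi_a]\cdot\nabla\theta$. The singularity of $\theta_0$ is logarithmic, so $\eta_a=p\theta+p_2\theta_+^2+O(\delta^2\w_{1/2}+\delta^3\w_+)$. It follows that
\begin{align*}
\partial_x\psi_a&=\partial_x\big(\psi_0+\LL\theta+K(p_2\theta_+^2)\big)+O(\delta^2\w_0+\delta^3\w_+),\\
\nabla\psi_a&=\nabla\psi_0+\nabla\LL\theta_++O(\delta\w_0+\delta^2\w_+),\\
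\nabla\theta&=-\nabla\psi_0/V+\nabla\theta_++O(\delta\w_0+\delta^2\w_+).
\end{align*}
As $\vv[\psi_0]\cdot\nabla\psi_0=0$, the last two lines give $\vv[\psi_a]\cdot\nabla\theta=\vv[\LL\theta_+]\cdot\nabla\theta_++O(\delta^2\w_1+\delta^3\w_+)$. We conclude with \eqref{linear} and Lemma~\ref{normal}.
\end{proof}

\section{Asymptotic behavior of the vortex}

Fix $\sigma\in(0,\frac1{10}]$, and let $\xi=\eta-\eta_a=q-q_\theta$.

\subsection{Stability of the wave field}

\begin{proposition}\label{stability}
On $[0,t_*]$ we have $\|\xi\|_2+U+\int|\eta|\w_1\dd z\lesssim\delta^{1-\sigma}$.
\end{proposition}
\begin{proof}
Put $\Lambda=\log L$ and $e=\delta+\|\xi\|_2$. The function $\xi$ is bounded. Splitting the integral that defines $u_\xi$ at $d=\delta$, we get $\|u_\xi\|_\infty\lesssim\Lambda^{1/2}e$. By \eqref{size},
\begin{equation}\label{Ue}
U\lesssim\Lambda^{1/2}e .
\end{equation}
We introduce the weight and the functionals
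\begin{gather*}
w=1+\delta\operatorname{sign}(V_0)\int_0^{x-X_1}\zeta,\qquad\zeta(s)=(\delta+|s|)^{-\sigma}\mathbf 1_{|s|<1},\\
H=\int w\,\mathfrak h_\theta\dd\mu\simeq\|\xi\|_2^2,\qquad\mathcal G=\int\zeta(x-X_1)\,\xi^2\dd\mu .
\end{gather*}
Then $H(0)\lesssim\delta^2$ and, by \eqref{entropy},
\[ \dot H=\int\mathfrak h_\theta D_tw\dd\mu-\int w\,\xi\,D_t(\beta+\theta)\dd\mu .\]

For the first integral, note that $D_tw\le\delta\zeta(x-X_1)\,(|\Gamma u_\nu|-\frac12|V_0|)$. Since $|u_\nu|\lesssim\int d^{-1}\dd\nu$, Jensen's inequality gives $\int(|\Gamma u_\nu|-\frac14|V_0|)_+\dd z\lesssim\delta^2$. The first integral is therefore at most $-c\delta\mathcal G+C\delta^{3-\sigma}$.

For the second one, we have $u=\vv[\psi_a]+u_\xi+\tilde u$. Proposition~\ref{residual} and \eqref{size} give
\[ D_t(\beta+\theta)=-\partial_xK\xi+\tilde u\cdot\nabla(\beta+\theta)+O\big(\delta U\w_1+\delta|u_\xi|+\delta^3\w_+\big).\]
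We use $\int\xi\,\partial_xK\xi\dd\mu=0$, $|w-1|\lesssim\delta$, $\|u_\xi\|_2\lesssim\|\xi\|_2$, $\|\w_+\|_2\lesssim\delta^{-1/2}$ and \eqref{point}. This leads to
\[ \dot H\le-c\delta\mathcal G+C\delta^{3-\sigma}+C\delta e^2+C\delta U\int|\xi|\w_1\dd z .\]
We split the last integral at $r=\delta$ and at $r=\Lambda^{-1/\sigma}$. In the middle region $\zeta(x-X_1)\gtrsim r^{-\sigma}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{local}
\int|\xi|\w_1\dd z\lesssim\delta+\Lambda^{-1/2}\mathcal G^{1/2}+(\log\Lambda)^{1/2}\|\xi\|_2 .
\end{equation}
By \eqref{Ue}, \eqref{local} and Young's inequality,
\[ \dot H\le C\delta(\Lambda\log\Lambda)^{1/2}(H+\delta^2)+C\delta^{3-\sigma}.\]
Over a time $SL$, the factor in Gronwall's lemma is $\exp(CS(\Lambda\log\Lambda)^{1/2})=\delta^{-o(1)}$. Hence $e\le\delta^{1-\sigma/2-o(1)}$. The claim follows from \eqref{Ue}, \eqref{size} and the bound $\int|\xi|\w_1\lesssim\Lambda^{1/2}e$.
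\end{proof}

\subsection{The drift}

\begin{proposition}\label{driftprop}
For every $t_1\le t_*$,
\[ \beta(Y(t_1))=\beta(Y_0)+\Gamma\int_0^{t_1}\PP(Y)\dd t+O(\delta^{1-2\sigma}).\]
\end{proposition}
\begin{proof}
Let $\Theta=\theta_0+\theta_-$. By \eqref{system} and the antisymmetry of $\partial_xK$,
\begin{equation}\label{dual}
\frac{\mathrm d}{\mathrm dt}\int\eta\Theta\dd\mu=\int\eta\,(\partial_t-\partial_x\LL)\Theta\dd\mu+\int\eta\,u\cdot\nabla\Theta\dd\mu-\Gamma\int\partial_x\LL\Theta\dd\nu .
\end{equation}

\emph{First term.} By \eqref{linear}, Proposition~\ref{stability}, \eqref{point} and \eqref{Ydot}, it equals $\Gamma\frac{\mathrm d}{\mathrm dt}\beta(Y)+O(\delta^{3-2\sigma})$.

\emph{Second term.} Since $\vv[\psi_0]\cdot\nabla\psi_0=0$,
\[ u\cdot\nabla\Theta=\tilde u\cdot\nabla\Theta+O\big(\delta U\w_1+\delta|u_\eta|\w_-\big).\]
The weight $\w_+^2\w_-\lesssim\w_0$ has bounded integral. Thus \eqref{size} and Proposition~\ref{stability} give
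\[ \int(\eta^2+|u_\eta|^2)\,\w_-\dd z\lesssim\delta^2+\|\xi\|_2^2\lesssim\delta^{2-2\sigma}.\]
The second term is therefore $O(\delta^{3-2\sigma})$.

\emph{Third term.} The function $\partial_x\LL\Theta$ is bounded in $C^{1/2}$, so we may replace $\nu$ by the Dirac mass at $X$, with an error $O(\e^{\kappa/2})$. By parity, $\partial_x\LL\theta_0(X)=0$. Duhamel's formula gives
\[ \partial_x\LL\theta_-(t,X(t))=\Gamma\int_0^{t_1-t}\Psi\big(T,X_1(t+T)-X_1(t),Y(t+T)\big)\dd T,\]
where
\[ \Psi(T,x',y')=\sum_{n\le N}\frac1{2\pi}\int\omega_n^2\chi_n\,\varphi_n(k,Y(t))\,\varphi_n(k,y')\,e^{-i(kx'+\omega_nT)}\dd k .\]
By \eqref{gap}, $\Psi$ and its first derivatives are $O((1+T)^{-5})$ when $|x'-V_0T|\le2c_0T$. Let $V=V(Y(t))$. By Propositions~\ref{core} and~\ref{stability},
\[ |X_1(t+T)-X_1(t)-VT|+|Y(t+T)-Y(t)|\lesssim\delta^{1-\sigma}(1+T)^2 .\]
Up to $O(\delta^{1-\sigma}+(1+t_1-t)^{-2})$, the integral in $T$ thus equals $\int_0^\infty\Psi(T,VT,Y(t))\dd T$.

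We compute it with the formula $\int_0^\infty e^{-i\vartheta T}\dd T=\pi\boldsymbol\delta_0(\vartheta)-i\,\mathrm{p.v.}\frac1\vartheta$, where $\boldsymbol\delta_0$ is the Dirac mass and $\vartheta=k(V+\lambda_n(k))$. The principal value does not contribute, because $\vartheta$ is odd in $k$ and the amplitude is even. The zeros $k=\pm k_n(V)$ give, by \eqref{FHell},
\[ \int_0^\infty\Psi(T,VT,Y)\dd T=\sum_{n\le N}\frac{k_n\lambda_n(k_n)^2\varphi_n(k_n,Y)^2}{|\lambda_n'(k_n)|}=\PP(Y).\]

Altogether, \eqref{dual} becomes
\[ \frac{\mathrm d}{\mathrm dt}\int\eta\Theta\dd\mu=\Gamma\frac{\mathrm d}{\mathrm dt}\beta(Y)-\Gamma^2\PP(Y)+O\big(\delta^{3-2\sigma}+\delta^2(1+t_1-t)^{-2}\big).\]
The integral $\int\eta\Theta\dd\mu$ vanishes at $t=0$. At $t=t_1$ we have $\Theta=\theta_0=O(\delta\w_1)$, so the integral is $O(\delta^{2-\sigma})$. We integrate over $[0,t_1]$, divide by $\Gamma$, and recall that $Y(0)=Y_0+O(\e)$.
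\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem~\ref{A}]
Equation \eqref{drift} says that $\beta(\bar Y(\delta t))=\beta(Y_0)+\Gamma\int_0^t\PP(\bar Y(\delta\tau))\dd\tau$. The function $\PP$ is smooth near $\bar Y([0,S])$. Proposition~\ref{driftprop} and Gronwall's lemma give
\[ |Y(t)-\bar Y(\delta t)|\lesssim\delta^{1-2\sigma}\qquad\text{on }[0,t_*].\]
Proposition~\ref{stability} gives $U\lesssim\delta^{1-\sigma}$. Since $1-2\sigma>\frac34$, both inequalities in \eqref{boot} are strict at $t_*$. By continuity, $t_*=SL$.

Proposition~\ref{core} now gives the concentration, the energy ratio, and $\dot X_1=V(\bar Y(\delta t))+O(\delta^{1-2\sigma})$. As $\sigma$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Crossing an exponential shelf}

\begin{proof}[Proof of Theorem~\ref{B}]
For $b=e^{-2\alpha y}$, the speed $V=-\alpha\gamma/(2\pi)$ does not depend on $y$, so \eqref{slow} holds for every $S$. Up to normalization, the solutions of \eqref{SL} are
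\[ \varphi_n=\sqrt b\,\sin(ny),\qquad\lambda_n(k)=\frac{2\alpha f}{k^2+n^2+\alpha^2}.\]
Hence $k_n^2=4\pi f/\gamma-n^2-\alpha^2$ and $\PP(y)=\frac{b(y)}\pi\sum_{n\le N}\sin^2(ny)$. By Lemma~\ref{count}, the speed is exceptional for only countably many $\gamma$, and these satisfy $0<-V\le\lambda_1(0)$. For the other values Theorem~\ref{A} applies. If $N\ge1$, then $\PP$ is positive on $(0,\pi)$ and vanishes at $\pi$, so $\bar Y$ is global and tends to $\pi$. If $N=0$, then $\bar Y$ is constant.
\end{proof}

\begin{example}
Suppose that $2(1+\alpha^2)<4\pi f/\gamma<4+\alpha^2$, as is the case for $\alpha=f=1$ and $\gamma=3$. Then $N=1$ and $1+\alpha^2<k_1^2<3$. Thus $\omega_1'(k_1)<0$ and $\omega_1''(k_1)\ne0$, and the speed is not exceptional. The cyclone follows
\[ \cot\bar Y(s)=\cot Y_0-\frac{\gamma s}\pi .\]
As $s\to\infty$ it keeps the fraction $e^{-2\alpha(\pi-Y_0)}$ of its energy. The anticyclone with circulation $-\Gamma$ keeps both its depth and its energy.
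\end{example}

\appendix
\section{Green's function expansion}

\begin{proof}[Proof of Proposition~\ref{green}]
The substitution $\psi=\sqrt b\,\phi$ gives $K=\sqrt{b(y)b(y')}\,G$, where $G$ is the Dirichlet Green's function of $-\Delta+\mathcal V$ and $\mathcal V=b^{1/2}(b^{-1/2})''$. The operator $-\partial_y^2+\mathcal V$ has quadratic form $\int|(\sqrt b\,\phi)'|^2/b$, so its eigenvalues are positive. Expanding in its eigenfunctions, we see that $G(\cdot,z')$ is bounded in $L^2$, and that $G$ and its derivatives decay exponentially for $d\ge1$.

Write $G=G_0+G_1$, where $G_0$ is the Green's function of $-\Delta$ and $G_1=-G_0\mathcal VG$. By reflection, for bounded $d$,
\begin{equation}\label{images}
G_0=\Xi(z-z')-\Xi(z-z'_0)-\Xi(z-z'_\pi)+\text{a smooth function}.
\end{equation}
By the Cauchy--Schwarz inequality $G_1$ is bounded, so $G$ has at most a logarithmic singularity. The map $z\mapsto\nabla_zG_0(z,\cdot)$ is bounded in $L^{3/2}$ and $\frac12$-H\"older in $L^1\cap L^{5/4}$. Hence $\nabla_zG_1$ is bounded and $\frac12$-H\"older in $z$. By symmetry $\nabla_{z'}G_1$ is bounded too, so $z'\mapsto G(\cdot,z')$ is $\frac12$-H\"older in $L^3$. Therefore $\nabla_zG_1$ is also $\frac12$-H\"older in $z'$, and $G_1\in C^{1,1/2}(\bar\Omega\times\bar\Omega)$. Together with \eqref{images}, this proves (a) and (b).

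For (c), the horizontal part of $K_v$ is $(v_1(z)-v_1(z'))\partial_xK=O(\|\nabla v\|_\infty)$. In the vertical part, the first two terms of \eqref{images} produce bounded multiples of
\[ \frac{(v_2(z)-v_2(z'))(y-y')}{|z-z'|^2}\qquad\text{and}\qquad\frac{(v_2(z)+v_2(z'))(y+y')}{|z-z'_0|^2}.\]
Both are $O(\|\nabla v\|_\infty)$, since $v_2$ vanishes on the shore. The third term is similar, and all remaining terms are $O(\|v_2\|_\infty(1+\log_+\frac1d))$.

For (d), the mean value property gives $K^\sharp=\sqrt{b(y)b(y')}\,(G_0^\sharp+G_1)$, where $G_0^\sharp(\cdot,z')$ is the convolution of $j_\rho$ with the odd periodic extension of $G_0(\cdot,z')$. Hence $|\nabla^jG_0^\sharp|\lesssim(\rho+d)^{-j}e^{-cd}$ for $j\ge1$. If $\xi$ is bounded, then $G\xi$ is bounded in $C^{1,1/2}(\bar\Omega)$, and Schauder's estimates bound $G_1\xi$ in $C^3(\bar\Omega)$. The claims follow by integration.
\end{proof}

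\end{document}
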